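\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lconjecture}{Conjecture}
\renewcommand{\thelconjecture}{\Alph{lconjecture}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Phase transitions with bounded index:\\ Finiteness of ends in every dimension}
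\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A long-standing conjecture asserts that a bounded entire solution to the Allen--Cahn equation with finite Morse index has finitely many ends. It was known up to dimension seven, where stable solutions are classified.

We prove the conjecture in every dimension. Moreover, the number of ends is at most the multiplicity of any blow-down. Together with recent multiplicity estimates, this gives the optimal bound $\frac12(1+\sqrt{n-2})$ in $\R^n$ for $n\geq 11$, whatever the index.

The main new tool is an exact identity for the second variation, which attaches a test vector field to each nodal domain. It requires no sheeting, flatness or energy assumption. It yields a density estimate for each individual nodal domain of a stable solution, and shows that a solution of index $I$ has at most $nI$ bounded nodal domains.
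\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Minimal surfaces and phase transitions}
Let $W(s)=\frac14(1-s^2)^2$. In this article a \emph{solution} is always an entire solution $u:\R^n\to[-1,1]$, $n\geq2$, to the Allen--Cahn equation
\begin{equation}\label{eq:AC}
\Delta u=W'(u)=u^3-u\,.
\end{equation}
Its energy and second variation are
$$
\cE(u,U)=\int_U e\,,\quad e:=\tfrac12|\nabla u|^2+W(u)\,,\qquad Q(\xi)=\int |\nabla\xi|^2+(3u^2-1)\xi^2\,.
$$
We call $u$ \emph{stable} in $U$ if $Q\geq0$ on $C_c^1(U)$. Its \emph{Morse index} is the supremum of the dimensions of subspaces of $C_c^1(\R^n)$ on which $Q$ is negative definite. We write $Z=\{u=0\}$, and call the connected components of $U\setminus Z$ the \emph{nodal domains} in $U$.

At large scales $Z$ is expected to resemble a minimal hypersurface. Two basic theorems restrict the topology at infinity of complete two-sided minimal hypersurfaces in $\R^n$, $n\geq4$. Stable ones have a single end (Cao--Shen--Zhu \cite{CSZ97}), and those of finite index have finitely many (Li--Wang \cite{LW02}). Both theorems hold in all dimensions, including those in which no classification is available. Our goal is to obtain their counterparts for \eqref{eq:AC}.

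\subsection{The conjectural picture}
We take the following formulation from Florit-Simon \cite[Conjecture B]{FS26}, who traces it to earlier problem lists and surveys.

\begin{lconjecture}[Finite index implies finite ends]\label{conj}
If $n\geq3$ and $u$ has finite Morse index, then $Z\setminus\overline{B_R}$ has finitely many connected components for some $R>0$.
\end{lconjecture}

The progress so far is as follows.
\begin{itemize}
\item Wang--Wei \cite{WW19a} proved the planar statement. Gui--Wang--Wei \cite{GWW20} treated axially symmetric solutions for $3\leq n\leq10$.
\item Under the bound $\cE(u,B_R)\leq CR^{n-1}$, Florit-Simon \cite{FS26} described the ends for $n=3$. He also showed that $u$ is one-dimensional for $n=4$, and for $5\leq n\leq7$ conditionally on the classification of stable solutions.
\item Stable solutions are now classified for $n\leq7$, see \cite{OAI26} and \cite{LLW26}. Conjecture \ref{conj} is known for $n=3$ \cite{LWWW26,Hu26}. It is also known for $4\leq n\leq7$, where finite index solutions are one-dimensional \cite{LLW26,LZ26}.
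\item In every dimension, Gui--Jin--Liu--Wang--Wei--Zhao proved that finite index implies $\cE(u,B_R)\leq CR^{n-1}$ \cite{GJ26a}. They also found the optimal bound for the multiplicity of blow-downs when $n\geq 11$ \cite{GJ26b}.
\end{itemize}

The last two results only detect parts of $Z$ with area of order $R^{n-1}$. For $n=8$ this is not a serious limitation, since blow-downs have multiplicity one and are smooth away from the origin. From $n=9$ on, blow-downs can be singular along rays. Near such a ray $u$ is modelled, at unit scale, on stable solutions which are not one-dimensional \cite{PW13,LWW17} and have not been classified. A priori, infinitely many compact components or thin ends of $Z$ could hide there without affecting any blow-down. Ruling this out requires a statement about the nodal domains of \emph{arbitrary} stable solutions.

\subsection{Main results}
Our first result proves Conjecture \ref{conj}.

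\begin{theorem}[Finiteness of ends]\label{thm:ends}
Let $n\geq3$, and let $u$ be a solution with finite Morse index. Then, for every $R>0$, both $\{u=0\}\setminus\overline{B_R}$ and $\{u\neq0\}\setminus\overline{B_R}$ have finitely many connected components.
\end{theorem}

Let $N(u)$, the \emph{number of ends}, be the supremum over $R$ of the number of unbounded components of $Z\setminus\overline{B_R}$. Every blow-down of a nonconstant finite index solution is a minimal cone with a constant integer multiplicity; see Section \ref{sec:blow}.

\begin{theorem}[Ends and multiplicity]\label{thm:mult}
Let $n\geq3$, let $u$ be a nonconstant solution with Morse index $I<\infty$, and let $k$ be the multiplicity of any of its blow-downs. Then
$$1\leq N(u)\leq k\,.$$
Moreover, $u$ has at most $nI+k+1$ nodal domains in $\R^n$, and $Z$ has at most $nI+k$ connected components.
\end{theorem}

The known bounds on $k$ then give a count which does not depend on the index.

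\begin{corollary}[Optimal number of ends]\label{cor:sharp}
Let $u$ be a nonconstant solution with finite Morse index.
\begin{itemize}
\item If $n\geq11$, then $N(u)\leq\frac12\big(1+\sqrt{n-2}\big)$. Every positive integer in this range is attained by a stable solution.
\item If $4\leq n\leq9$, then $N(u)=1$. If $u$ is also stable, then $Z$ is connected and there are exactly two nodal domains.
\end{itemize}
\end{corollary}

The examples attaining the bound are those of \cite{GJ26b}. For $n=10$ we do not quote a bound on $k$; Theorems \ref{thm:ends} and \ref{thm:mult} hold there as in any other dimension.

\medskip
\noindent{\bf Nodal domains}

These results rest on two theorems whose proofs use only classical tools, and no energy bound. The first is in the spirit of Courant's theorem.

\begin{theorem}[Bounded nodal domains]\label{thm:courant}
A solution in $\R^n$ with Morse index $I<\infty$ has at most $nI$ bounded nodal domains. In particular, a stable solution has none.
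\end{theorem}

The second is a density estimate, reminiscent of that of Caffarelli--C\'ordoba \cite{CC95} for minimisers. It holds for stable solutions, and for each nodal domain separately.

\begin{theorem}[Density estimate]\label{thm:density}
There are $c_n,R_n>0$ such that the following holds. Let $u$ be a solution which is stable in $B_R(x_0)$, with $R\geq R_n$ and $u(x_0)=0$. Then every nodal domain $\Omega$ in $B_R(x_0)$ which meets $B_1(x_0)$ satisfies
$$\cE(u,\Omega)\geq c_nR^{n-1}\,.$$
\end{theorem}

Theorem \ref{thm:ends} follows from these two theorems and the energy bound of \cite{GJ26a}. In the bounded energy density setting of \cite{FS26}, its proof is therefore independent of the recent literature. The estimates of \cite{GJ26b,LLW26} enter only in Corollary \ref{cor:sharp}.

\subsection{Overview of the proofs}
\begin{itemize}
\item Set $a=|u|(1+|u|)$, so that \eqref{eq:AC} reads $\Delta u=a(u-\sgn u)$. We freeze $a$, replace $\sgn u$ by the indicator function $\chi$ of a nodal domain, and solve the \emph{linear} equation $\Delta v=a(v-\chi)$. The function $v$ is a phase field for that one domain.
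\item We test stability with the partial derivatives of $v$. Up to cutoff terms, the sum of the second variations is \emph{exactly} $-\int(1+2|u|-u^2)|G|^2$, for an explicit vector field $G$ (Proposition \ref{prop:identity}). Heuristically, $|G|^2$ is the attraction between the boundary of the domain and the rest of $Z$. The identity thus replaces the Toda stability inequality of Wang--Wei \cite{WW19b}, without any need for graphical layers. It gives Theorem \ref{thm:courant} by linear algebra.
\item From $v$ we build a weight which selects the layers bounding the domain. The weighted stress-energy tensor is divergence free up to an error which is \emph{quadratic} in $G$. By stability this error is $R^{-2}$ times the mass, so each nodal domain has its own almost-monotonicity formula. This proves Theorem \ref{thm:density}.
\item In a blow-down, the interface between two given nodal domains becomes a stationary varifold inside the limit cone. It must be a constant multiple of the cone, and counting these multiples gives Theorem \ref{thm:mult}.
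\end{itemize}

Several ingredients have well-known ancestors. Solving a linear equation for each end is the starting point of \cite{CSZ97,LW02}. Summing second variations over the components of a vector field is the device behind the Sternberg--Zumbrun inequality \cite{SZ98} and the index bounds of Ros \cite{Ros06}. The monotonicity computation is Modica's \cite{Mod89}. To our knowledge, the choice of $v$ and the resulting identity are new.

\section{Previous results from the literature}

\subsection{General facts about solutions}\label{sec:facts}
We use the following standard facts.
\begin{enumerate}
\item[(F1)] Solutions are real analytic, with derivative bounds depending only on $n$ and the order. Hence they form a compact set in $C^\infty_{\rm loc}$. A limit of solutions which are stable in $B_j$, $j\to\infty$, is stable. The solution $u\equiv0$ is unstable in large balls. Finite index implies stability outside a ball.
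\item[(F2)] One has $|\nabla u|^2\leq2W(u)$ \cite{Mod85}, and $r^{1-n}\cE(u,B_r(x))$ is nondecreasing in $r$ \cite{Mod89}.
\item[(F3)] The only nonnegative solutions are $0$ and $1$, by the sliding method (see \cite{BCN97}). So a nonconstant solution changes sign. By the strong maximum principle it satisfies $|u|<1$ and takes both signs near each zero. By Hopf's lemma it has a zero at which $\nabla u\neq0$.
\item[(F4)] If $u$ is nonconstant, $Z$ has measure zero and is locally connected. Bounded semianalytic sets, such as the intersection of $\{u\neq0\}$ with an annulus, have finitely many components \cite[Corollary 2.7]{BM88}.
\end{enumerate}

Constant solutions are trivial for all our statements, so from now on $u$ is nonconstant. We set
$$
t=|u|\,,\qquad p=1-t\,,\qquad a=t(1+t)\,.
$$
By \eqref{eq:AC} and (F2),
\begin{equation}\label{eq:basic}
\Delta p=ap\ \text{ in }\R^n\setminus Z\,,\qquad |\nabla p|\leq\sqrt2\,p\,,\qquad \tfrac14p^2\leq e\leq2p^2\,.
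\end{equation}

\begin{lemma}\label{lem:unbounded}
If $u$ has finite index, then $Z$ is unbounded.
\end{lemma}
\begin{proof}
Otherwise we may assume $u>0$ outside a ball. Limits of translates of $u$ to infinity are stable and nonnegative, hence equal to $1$. Thus $p\to0$, and $\Delta p\geq p$ outside a ball. By comparison $p\leq C\exp(-|x|)$, so $u$ has finite energy. By (F2) the energy vanishes, a contradiction.
\end{proof}

\subsection{Energy growth and blow-downs}\label{sec:blow}
\begin{theorem}[{\cite[Theorem 1.1]{GJ26a}}]\label{thm:energy}
If $u$ has finite Morse index, there is $\Lambda<\infty$ such that $\cE(u,B_r(x))\leq\Lambda r^{n-1}$ for all $x\in\R^n$ and $r>0$.
\end{theorem}

Let $\sigma=\int_{-1}^1\sqrt{2W}$. Define $(n-1)$-varifolds $V_R$ by
\begin{equation}\label{eq:VR}
V_R(f)=\frac{1}{\sigma R^{n-1}}\int f\big(x/R,\nu(x)^\perp\big)\,e(x)\,dx\,,
\end{equation}
where $\nu=\nabla u/|\nabla u|$, and $\nu$ is a fixed unit vector at critical points. A \emph{blow-down} is a limit $V$ of $V_{R_j}$ with $R_j\to\infty$.

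Assume the conclusion of Theorem \ref{thm:energy}. By Hutchinson--Tonegawa \cite{HT00} and (F2), blow-downs exist and are nonzero stationary integral cones. Moreover,
\begin{equation}\label{eq:discrepancy}
\int_{B_R}\big(e-|\nabla u|^2\big)=o(R^{n-1})\,.
\end{equation}
The density of such a cone at its vertex is at least one, so
\begin{equation}\label{eq:densone}
\lim_{r\to\infty}r^{1-n}\cE(u,B_r)\geq\sigma\omega_{n-1}\,,
\end{equation}
where $\omega_{n-1}$ is the volume of the unit ball in $\R^{n-1}$.

Suppose in addition that $n\geq3$ and that $u$ is stable outside a ball. Let $\cC$ be the support of $V$. By Tonegawa--Wickramasekera \cite{TW12}, $\cC\setminus\{0\}$ is a smooth embedded hypersurface outside a closed set of dimension at most $n-8$. In particular $\cH^{n-2}(\sing\cC)=0$. A stationary integral $(n-1)$-varifold in $\R^n$ with this property and with connected support has connected regular part \cite[Theorem 3.2]{Wic14}. By the constancy theorem \cite[Theorem 41.1]{Sim83},
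$$V=k|\cC|\quad\text{for an integer }k\geq1\,,$$
which we call the \emph{multiplicity}. Since $\cC$ is a cone, $\reg\cC$ also has connected intersection with every annulus centred at the origin.

\begin{theorem}[Multiplicity bounds]\label{thm:k}
Let $u$ be a nonconstant solution with finite index, and let $k$ be the multiplicity of a blow-down.
\begin{enumerate}
\item[(i)] If $4\leq n\leq9$, then $k=1$ (\cite[Theorem 1.3]{LLW26}, in the form of \cite[Corollary B]{LZ26}).
\item[(ii)] If $n\geq11$, then $n\geq3+4k(k-1)$. Conversely, whenever $k\geq2$ and $n\geq3+4k(k-1)$, there is a stable solution whose zero set consists of exactly $k$ ordered entire graphs (\cite[Theorem 1.2]{GJ26b}, for equal wells).
\end{enumerate}
\end{theorem}

\section{A stability identity for nodal domains}

\subsection{Setting and main result}
\begin{definition}\label{def:pair}
A \emph{colouring} in an open set $U$ is a bounded function $\chi:U\setminus Z\to\R$ which is constant on each nodal domain in $U$. A \emph{potential} for $\chi$ is a bounded weak solution of
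\begin{equation}\label{eq:v}
\Delta v=a(v-\chi)\quad\text{in }U\,.
\end{equation}
To the pair $(\chi,v)$ we associate
$$
y=v-\chi\,,\qquad\theta=\frac{v-\chi t}{p}\,,\qquad G=p\nabla\theta\,.
$$
The pair is \emph{admissible} if $\chi$ takes values in $\{0,1\}$ and $0\leq\theta\leq1$.
\end{definition}

The function $\chi t$, extended by zero on $Z$, is locally Lipschitz. Hence so are $a\chi$ and $\theta$. By elliptic regularity $v\in W^{3,s}_{\rm loc}(U)$ for all $s<\infty$, and $v$ is smooth outside $Z$. There we have
\begin{equation}\label{eq:yG}
y=p(\theta-\chi)\,,\qquad G=\nabla v+(\theta-\chi)\nabla t\,.
\end{equation}

The model example is $\chi=\alpha+\beta\sgn u$, with constants $\alpha,\beta$. Then $v=\alpha+\beta u$ is a potential, $\theta\equiv\alpha$ and $G\equiv0$. For a $\{0,1\}$-valued colouring, one should therefore expect $\theta\approx\frac12$ on layers across which $\chi$ jumps, and $\theta\approx\chi$ on the other layers.

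\begin{proposition}[Stability identity]\label{prop:identity}
Let $v$ be a potential for a colouring $\chi$ in $U$. For every $\eta\in C_c^\infty(U)$,
\begin{equation}\label{eq:identity}
\sum_{i=1}^nQ(\eta\,\partial_iv)=-\int\eta^2(1+2t-t^2)|G|^2+\int|\nabla\eta|^2|\nabla v|^2-2\int\eta\,ay\,\nabla\eta\cdot G\,.
\end{equation}
In particular,
\begin{equation}\label{eq:stab}
\sum_{i=1}^nQ(\eta\,\partial_iv)+\frac12\int\eta^2|G|^2\leq\int|\nabla\eta|^2\big(|\nabla v|^2+2a^2y^2\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Since $v\in W^{3,2}_{\rm loc}$, integration by parts gives
$$
\sum_iQ(\eta\,\partial_iv)=\int|\nabla\eta|^2|\nabla v|^2+\int\eta^2J\,,\qquad J:=(3t^2-1)|\nabla v|^2-\nabla v\cdot\nabla\Delta v\,.
$$
We compute $J$ inside a nodal domain. Write $q=\theta-\chi=y/p$ and $a'=1+2t$. Then
$$\nabla\Delta v=a\nabla v+a'pq\nabla t\,,\qquad 3t^2-1-a=-a'p\,,\qquad \nabla v+q\nabla t=G\,.$$
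Hence
$$
J=-a'p\,\nabla v\cdot(\nabla v+q\nabla t)=-a'p|G|^2+a'pq\,\nabla t\cdot G\,.
$$
Both $y$ and $p$ solve $\Delta f=af$, so the field $pG=p\nabla y-y\nabla p$ is divergence free. Using $p\nabla q=G$, we get
$$
\dv(ayG)=\nabla(aq)\cdot pG=a'pq\,\nabla t\cdot G+a|G|^2\,.
$$
Since $a'p+a=1+2t-t^2$, we conclude that
$$
J=-(1+2t-t^2)|G|^2+\dv(ayG)\quad\text{in }U\setminus Z\,.
$$

On the support of $\eta$, the field $ayG$ is $O(t)$ and its divergence is bounded. Multiply by $\eta^2h(t/\ep)$, where $h$ is smooth, $h=0$ on $[0,1]$ and $h=1$ on $[2,\infty)$, and integrate by parts. The term containing $h'$ is at most a constant times $|\{0<t<2\ep\}\cap\operatorname{spt}\eta|$, which tends to zero with $\ep$. This proves \eqref{eq:identity}. Then \eqref{eq:stab} follows from $1+2t-t^2\geq1$ and Young's inequality.
\end{proof}

\subsection{Construction of admissible pairs}
\begin{lemma}\label{lem:exist}
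Let $U$ be a ball or an annulus, $\chi$ a $\{0,1\}$-valued colouring in $U$, and $\lambda\in[0,1]$. Let $v$ be the solution of \eqref{eq:v} with $v-\chi t-\lambda p\in H_0^1(U)$. Then $(\chi,v)$ is admissible.
\end{lemma}
\begin{proof}
The function $f=\chi t$ is continuous and nonnegative, and $\Delta f=-ap\chi=a(f-\chi)$ where $f>0$. Composing $f$ with smooth convex approximations of $s\mapsto s_+$ which vanish near $0$ shows that $\Delta f\geq a(f-\chi)$ weakly in $U$. So $\chi t$ is a subsolution of \eqref{eq:v}. The same argument for $1-\chi$ shows that $1-(1-\chi)t=\chi t+p$ is a supersolution. As $a\geq0$, the maximum principle gives $\chi t\leq v\leq\chi t+p$.
\end{proof}

If $(\chi,v)$ is admissible then so is $(1-\chi,1-v)$, with $\theta$ replaced by $1-\theta$. We also have
\begin{equation}\label{eq:adm}
0\leq\chi t\leq v\leq1\,,\qquad \min\{v,1-v\}\leq|y|\leq p\,,\qquad |\nabla v|\leq C(n)\ \text{ at distance at least $1$ from }\partial U\,.
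\end{equation}
The last bound holds because $|\Delta v|\leq2$.

\section{A monotonicity formula for each nodal domain}
In this section, constants $C,c>0$ depend only on $n$. For an admissible pair we set
$$
\zeta=\min\big\{|\theta-\chi|,\,|\theta-\tfrac12|\big\}\,,\qquad \cD=|G|^2+p^2\zeta^2\,.
$$
Thus $\zeta$ is the distance from $\theta$ to its expected values. We first show that stability controls the defect $\cD$, and then that $\cD$ controls the error in a weighted monotonicity formula.

\subsection{Estimates at unit scale}
\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
There are $L\geq3$ and $\tau\in(0,\frac12)$, depending only on $n$, such that the following holds. Let $u$ be stable in $B_L$, and let $\chi$ be a $\{0,1\}$-valued colouring in $B_2$ which equals $1$ somewhere in $B_1$. Then $\sup_{B_2}\chi t>\tau$.
\end{lemma}
\begin{proof}
Otherwise there are solutions $u_j$, stable in $B_j$, and functions $f_j=\chi_j|u_j|$ such that $\sup_{B_2}f_j\to0$ and $f_j(x_j)>0$ for some $x_j\in B_1$. Along a subsequence $u_j\to u_\infty$, which is stable and hence not identically zero. By analyticity there is $\ell\geq1$ such that, at every point of $\overline{B_2}$, some derivative of $u_\infty$ of order at most $\ell$ is nonzero. The constants in this proof may depend on $u_\infty$.

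Let $z_j$ maximise $f_j(z)^{1/(\ell+1)}-|z-x_j|$ over $\overline{B_1(x_j)}$. The maximum is positive, so $m_j:=f_j(z_j)>0$ and $|z_j-x_j|\to0$. For large $j$,
\begin{equation}\label{eq:pick}
f_j(z)^{1/(\ell+1)}\leq m_j^{1/(\ell+1)}+|z-z_j|\quad\text{in }B_{1/2}(z_j)\,.
\end{equation}
Since $|u_j(z_j)|=m_j\to0$, the quantity $\max_{1\leq|\gamma|\leq\ell}|D^\gamma u_j(z_j)|$ is bounded away from zero. Define $\delta_j>0$ by
$$
\max_{1\leq|\gamma|\leq\ell}\delta_j^{|\gamma|}|D^\gamma u_j(z_j)|=m_j\,.
$$
Then $\delta_j^\ell\leq Cm_j$.

Set $h_j(x)=u_j(z_j+\delta_jx)/u_j(z_j)$. Its derivatives of orders $1$ to $\ell$ at the origin have maximum modulus $1$, and those of order $\ell+1$ are $O(\delta_j)$ everywhere. A subsequence therefore converges in $C^2_{\rm loc}$ to a nonconstant polynomial $h$ with $h(0)=1$. It is harmonic, because $\Delta h_j=O(\delta_j^2|h_j|)$.

In a fixed small ball about the origin we have $h_j>0$ for large $j$, and so $h_j(x)=f_j(z_j+\delta_jx)/m_j$. As $\delta_j=o(m_j^{1/(\ell+1)})$, \eqref{eq:pick} gives $h\leq1$ in that ball. This contradicts the strong maximum principle.
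\end{proof}

\begin{lemma}[Local rigidity]\label{lem:local}
After enlarging $L=L(n)$, the following holds. If $u$ is stable in $B_L$, $|u(0)|\leq\frac34$, and $(\chi,v)$ is admissible in $B_L$, then
$$\int_{B_1}\zeta^2\leq C\int_{B_L}|G|^2\,.$$
\end{lemma}
\begin{proof}
Otherwise there are $u_j,\chi_j,v_j$ satisfying the hypotheses in $B_j$, with
\begin{equation}\label{eq:contra}
\int_{B_1}\zeta_j^2>j\ep_j^2\,,\qquad \ep_j^2:=\int_{B_j}|G_j|^2\,.
\end{equation}
In particular $\ep_j\to0$. We pass to subsequences freely, and constants may depend on the sequence. The limit $u_\infty$ of $u_j$ is stable and $|u_\infty(0)|\leq\frac34$, so it is nonconstant. By (F3) it has a zero $z$ with $\nabla u_\infty(z)\neq0$.

Fix a ball $B$ containing $\overline{B_2}$ and $z$. By \eqref{eq:basic}, the $p_j$ are uniformly bounded below on $B$. Poincar\'e's inequality gives constants $\bar\theta_j$ with $\|\theta_j-\bar\theta_j\|_{H^1(B)}\leq C\ep_j$.

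\smallskip
\noindent{\bf Step 1.} The value of $\bar\theta_j$.

In a small fixed cylinder $B'\subset B$ around $z$, the set $Z_j$ is a single smooth graph for large $j$. Hence $\chi_j=\alpha+\beta\sgn u_j$ in $B'$, where $\alpha\in\{0,\frac12,1\}$ and $\beta$ may be taken independent of $j$. The function
$$v_j-\alpha-\beta u_j=(\theta_j-\alpha)p_j$$
solves $\Delta f=a_jf$ in $B'$. Test this equation with a fixed $0\leq\psi\in C_c^\infty(B')$ such that $\psi(z)>0$. We obtain
$$
(\bar\theta_j-\alpha)\int\big(\nabla p_j\cdot\nabla\psi+a_jp_j\psi\big)=O(\ep_j)\,.
$$
The integral equals $2\int_{Z_j}|\nabla u_j|\psi\,d\cH^{n-1}$, which has a positive limit. Therefore
\begin{equation}\label{eq:alpha}
\|\theta_j-\alpha\|_{L^2(B)}\leq C\ep_j\,.
\end{equation}

\noindent{\bf Step 2.} Conclusion.

If $\alpha=\frac12$, then \eqref{eq:alpha} contradicts \eqref{eq:contra}. Otherwise, by symmetry, we may assume $\alpha=0$. By \eqref{eq:adm}, $v_j$ converges uniformly on $B$ to some $v_\infty\geq0$, and $\Delta v_\infty\leq2v_\infty$ weakly. Since $v_j\leq t_j+\theta_j$, we have $v_\infty\leq|u_\infty|$, and so $v_\infty(z)=0$. The strong maximum principle gives $v_\infty\equiv0$.

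Thus $\chi_jt_j\leq v_j\to0$ uniformly on $B_2$. By Lemma \ref{lem:nondeg}, $\chi_j=0$ in $B_1$ for large $j$. Then $\zeta_j\leq\theta_j$ in $B_1$, and \eqref{eq:alpha} again contradicts \eqref{eq:contra}.
\end{proof}

\subsection{The defect estimate}
The next inequality handles the region where $u$ is close to $\pm1$.

\begin{lemma}\label{lem:hardy}
Let $f$ be bounded, compactly supported, and locally Lipschitz in $\R^n\setminus Z$. Then
$$
\int p^2f^2\leq C\int_{\{t>1/2\}}p^2|\nabla f|^2+C\int_{\{t\leq3/4\}}f^2\,.
$$
\end{lemma}
\begin{proof}
Let $g=h(t)f$, where $h$ is a cutoff with $h=0$ on $[0,\frac12]$ and $h=1$ on $[\frac34,1]$. Testing $\Delta p=ap$ with $pg^2$ gives
$$\int\big(|\nabla p|^2+ap^2\big)g^2=-2\int pg\,\nabla p\cdot\nabla g\,,\qquad\text{hence}\qquad\int ap^2g^2\leq\int p^2|\nabla g|^2\,.$$
The claim follows, since $a\geq\frac34$ on the support of $g$ and $\nabla t$ is bounded.
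\end{proof}

\begin{proposition}[Defect estimate]\label{prop:defect}
Let $r\geq L$. If $u$ is stable in $B_{8r}$ and $(\chi,v)$ is admissible in $B_{8r}$, then
$$
\int_{B_r}\cD\leq\frac{C}{r^2}\int_{B_{8r}}y^2\,.
$$
\end{proposition}
\begin{proof}
\noindent{\bf Step 1.} The gradient of $v$.

Let $b$ be the continuous function on $[0,1]$ equal to $s$, $\frac12-s$ and $s-1$ on $[0,\frac14]$, $[\frac14,\frac34]$ and $[\frac34,1]$, respectively. Then $|b(v)|\leq|y|$ by \eqref{eq:adm}. Take a cutoff $\eta$ supported in $B_{5r}$, equal to $1$ in $B_{4r}$, with $|\nabla\eta|\leq1$. Testing \eqref{eq:v} with $\eta^2b(v)$ gives
$$
\int\eta^2b'(v)|\nabla v|^2\leq2\int\eta^2y^2+2\int\eta|y||\nabla\eta||\nabla v|\,.
$$
Where $b'(v)=-1$ we have $|y|\geq\frac14$, so $|\nabla v|\leq C|y|$ there by \eqref{eq:adm}. Elsewhere $b'(v)=1$. By Young's inequality, $\int_{B_{4r}}|\nabla v|^2\leq C\int_{B_{5r}}y^2$.

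\smallskip
\noindent{\bf Step 2.} The term $|G|^2$.

By stability, each $Q(\eta\,\partial_iv)$ in \eqref{eq:stab} is nonnegative. A cutoff between $B_{3r}$ and $B_{4r}$, together with Step 1, gives
$$\int_{B_{3r}}|G|^2\leq Cr^{-2}\int_{B_{5r}}y^2\,.$$

\noindent{\bf Step 3.} The term $p^2\zeta^2$.

Outside $Z$ we have $p|\nabla\zeta|\leq|G|$ a.e., and $p\zeta\leq|y|$. Lemma \ref{lem:hardy} with $f=\eta\zeta$, for a cutoff $\eta$ between $B_r$ and $B_{2r}$, gives
$$
\int_{B_r}p^2\zeta^2\leq C\int_{B_{2r}}|G|^2+\frac{C}{r^2}\int_{B_{2r}}y^2+C\int_{B_{2r}\cap\{t\leq3/4\}}\zeta^2\,.
$$
Cover $B_{2r}\cap\{t\leq\frac34\}$ by unit balls centred at a maximal $1$-separated subset. The concentric balls of radius $L$ lie in $B_{3r}$ and have bounded overlap. By Lemma \ref{lem:local}, the last term is at most $C\int_{B_{3r}}|G|^2$. Step 2 concludes the proof.
\end{proof}

\subsection{Monotonicity and growth}
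Let $T=e\,{\rm Id}-\nabla u\otimes\nabla u$ be the stress-energy tensor. Then $\dv T=0$. By (F2), $0\leq T\leq e\,{\rm Id}$ and $\operatorname{tr}T\geq(n-1)e$. For a locally Lipschitz weight $\Psi\geq0$, integrating $\dv(\Psi Tx)=\Psi\operatorname{tr}T+Tx\cdot\nabla\Psi$ over $B_r$ gives
\begin{equation}\label{eq:mono}
\frac{d}{dr}\Big(r^{1-n}\int_{B_r}\Psi e\Big)\geq-r^{1-n}\int_{B_r}e|\nabla\Psi|\,.
\end{equation}

Fix $\varphi\in C_c^\infty((\frac25,\frac35))$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[\frac9{20},\frac{11}{20}]$. Set $\Phi=\varphi^2$. For an admissible pair,
\begin{equation}\label{eq:Phi}
e\,|\nabla(\Phi(\theta))|\leq C\cD\,,\qquad \Phi(\theta)e\leq Cy^2\,,\qquad y^2\leq C\big(\Phi(\theta)e+\cD\big)\,.
\end{equation}
To see this, recall that $e$ is comparable to $p^2$ and that $y=p(\theta-\chi)$. Where $\Phi'(\theta)\neq0$ we have $\zeta\geq\frac1{20}$, so the first left-hand side is at most $Cp\zeta|G|$. Where $\Phi(\theta)\neq0$ we have $|\theta-\chi|\geq\frac25$, which gives the second bound. For the third, either $\Phi(\theta)=1$ and $y^2\leq4e$, or $|\theta-\frac12|>\frac1{20}$ and $|\theta-\chi|\leq20\zeta$.

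\begin{proposition}[Growth]\label{prop:growth}
There is $R_n$ such that the following holds for $R\geq R_n$. Let $u$ be stable in $B_R$, let $(\chi,v)$ be admissible in $B_R$, and assume that $\chi$ takes both values in $B_1$. Then
$$\int_{B_R}y^2\geq cR^{n-1}\,.$$
\end{proposition}
\begin{proof}
\noindent{\bf Step 1.} Unit scale.

Apply Lemma \ref{lem:nondeg} to $\chi$ and to $1-\chi$. Since $v\geq\chi t$ and $1-v\geq(1-\chi)t$, there are points of $B_2$ where $v>\tau$ and where $v<1-\tau$. By continuity, $\tau\leq v\leq1-\tau$ at some point of $B_2$. By \eqref{eq:adm}, $|y|\geq\tau/2$ on a ball of fixed radius around that point. Hence $\int_{B_3}y^2\geq c$.

\smallskip
\noindent{\bf Step 2.} Propagation.

Let $r_0\geq L$, to be chosen, and let $R\geq8r_0$. Set
$$
m(r)=r^{1-n}\int_{B_r}y^2\,,\qquad\mu(r)=r^{1-n}\int_{B_r}\Phi(\theta)e\,,\qquad M=\sup_{[r_0,R]}m\,.
$$
For $r_0\leq r\leq R/8$, Proposition \ref{prop:defect}, \eqref{eq:mono} and \eqref{eq:Phi} give
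$$
\mu'(r)\geq-CMr^{-2}\,,\qquad\mu(r)\leq Cm(r)\,,\qquad m(r)\leq C\mu(r)+CMr^{-2}\,.
$$
Integrating the first inequality from $r$ to $R/8$ yields $m(r)\leq Cm(R/8)+CM/r_0$. For $R/8\leq r\leq R$ we have $m(r)\leq8^{n-1}m(R)$ trivially. Thus
$$M\leq C_1m(R)+C_1M/r_0\,,$$
where $C_1=C_1(n)$ does not depend on $r_0$. Choose $r_0=\max\{L,2C_1\}$ and $R_n=8r_0$. Then $m(R)\geq m(r_0)/(2C_1)\geq c$, by Step 1.
\end{proof}

\section{Proofs of the main results}

\subsection{The density estimate --- Proof of Theorem \ref{thm:density}}
Take $x_0=0$ and $\chi={\bf 1}_\Omega$. By (F3), $\chi$ takes both values in $B_1$. Let $v$ be given by Lemma \ref{lem:exist} in $B_R$ with $\lambda=0$. Set $w=v-\chi t\in H_0^1(B_R)$, so that $y=w-\chi p$. Testing \eqref{eq:v} with $w$ gives
$$
\int|\nabla w|^2+aw^2=\int_\Omega\big(-\nabla t\cdot\nabla w+apw\big)\,.
$$
By Cauchy--Schwarz and \eqref{eq:basic},
$$
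\int|\nabla w|^2+aw^2\leq\int_\Omega|\nabla u|^2+ap^2\leq C\cE(u,\Omega)\,.
$$
Stability gives $\int w^2\leq\int|\nabla w|^2+3t^2w^2$, and $t^2\leq a$. Therefore
$$\int_{B_R}y^2\leq2\int w^2+2\int_\Omega p^2\leq C\cE(u,\Omega)\,.$$
Proposition \ref{prop:growth} concludes the proof.\qed

\subsection{Bounded nodal domains --- Proof of Theorem \ref{thm:courant}}
Suppose that $\Omega_1,\dots,\Omega_m$ are distinct bounded nodal domains, with $m>nI$. Let $\chi_l={\bf 1}_{\Omega_l}$.

\smallskip
\noindent{\bf Step 1.} Global potentials.

Minimise $\int_{B_R}|\nabla v|^2+a(v-\chi_l)^2$ over $H_0^1(B_R)$. The minimiser takes values in $[0,1]$, and the minimum is at most $\int a\chi_l$. Letting $R\to\infty$ along a sequence, we obtain a potential $v_l$ for $\chi_l$ in $\R^n$.

For $\gamma\in\R^m$, put $\chi=\sum\gamma_l\chi_l$ and $v=\sum\gamma_lv_l$. By lower semicontinuity, $\int|\nabla v|^2+ay^2<\infty$. Then $\Delta v=ay\in L^2$, so $\partial_iv\in H^1(\R^n)$. Applying \eqref{eq:stab} with standard cutoffs at radii tending to infinity gives
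\begin{equation}\label{eq:global}
\sum_{i=1}^nQ(\partial_iv)\leq-\frac12\int|G|^2\,.
\end{equation}

\noindent{\bf Step 2.} Linear algebra.

Let $E\subset C_c^1(\R^n)$ be an $I$-dimensional space on which $Q$ is negative definite. By maximality and density, $Q\geq0$ on the $Q$-orthogonal complement of $E$ in $H^1(\R^n)$. Requiring all the $\partial_iv$ to lie in this complement imposes $nI$ linear conditions on $\gamma$. Choose $\gamma\neq0$ satisfying them. By \eqref{eq:global}, $G=0$, so $\theta$ is a constant $\alpha$.

It follows that $f:=v-\alpha=(\chi-\alpha)t$. Then \eqref{eq:v} becomes $\Delta f=-(1-u^2)f$ in $\R^n$, so $f$ is analytic. On any one nodal domain $f=\beta u$ for a constant $\beta$, and hence $f=\beta u$ everywhere. This means that $\chi=\alpha+\beta\sgn u$.

But $\chi$ vanishes outside a ball, where $u$ takes both signs by Lemma \ref{lem:unbounded} and (F3). So $\chi\equiv0$, contradicting $\gamma\neq0$.\qed

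\subsection{Finiteness of ends --- Proof of Theorem \ref{thm:ends}}\label{sec:ends}
Let $D$ be either $\R^n$ or $\R^n\setminus\overline{B_\rho}$, with $\rho>0$. Since $n\geq3$, $D$ is simply connected.

\smallskip
\noindent{\bf Step 1.} Unbounded nodal domains.

Let $\Omega_1,\dots,\Omega_m$, $m\geq2$, be distinct unbounded nodal domains in $D$. For large $R$, each of them meets $\partial B_R$. This sphere is connected, so it contains a point $x_l\in\partial\Omega_l$ for every $l$, and $u(x_l)=0$.

For large $R$, the ball $B_{R/2}(x_l)$ lies in $D$ and $u$ is stable in it. Apply Theorem \ref{thm:density} to a component of $\Omega_l\cap B_{R/2}(x_l)$ which meets $B_1(x_l)$. We get $\cE(u,\Omega_l\cap B_{2R})\geq c_n(R/2)^{n-1}$. The $\Omega_l$ are disjoint, so Theorem \ref{thm:energy} gives
$$m\leq4^{n-1}\Lambda/c_n\,.$$

\noindent{\bf Step 2.} Bounded nodal domains.

If $D=\R^n$, there are at most $nI$ of them by Theorem \ref{thm:courant}. Otherwise, by (F4), only finitely many nodal domains in $D$ meet $B_{\rho+1}\setminus\overline{B_\rho}$. The remaining bounded ones are nodal domains in $\R^n$, so there are at most $nI$ of them. Thus $D\setminus Z$ has finitely many components.

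\smallskip
\noindent{\bf Step 3.} Components of the zero set.

Form the bipartite graph whose vertices are the components $\Gamma$ of $Z\cap D$ and the nodal domains $\Omega$ in $D$. Join $\Gamma$ to $\Omega$ when $\Gamma\cap\overline\Omega\neq\emptyset$. Closures and boundaries are taken relative to $D$. We recall the standard argument showing that this graph has no cycles.

Suppose that a cycle passes through $\Gamma,\Omega,\Gamma'$ consecutively. By (F4), the sets $\partial\Omega\cap\Gamma$ and $\partial\Omega\setminus\Gamma$ are closed in $D$. Choose a continuous $g:\overline\Omega\to[0,1]$ equal to $0$ on the first and to $1$ on the second. The map equal to $\exp(2\pi\mathrm{i}g)$ on $\overline\Omega$, and to $1$ elsewhere, is continuous on $D$. It therefore has the form $\exp(2\pi\mathrm{i}\tilde g)$, with $\tilde g:D\to\R$ continuous.

On $\overline\Omega$ the function $\tilde g-g$ is constant. So $\tilde g$ takes different values on $\partial\Omega\cap\Gamma$ and on $\partial\Omega\cap\Gamma'$. On the other hand, the union of the vertices of the cycle other than $\Omega$ is connected. It contains $\Gamma\cup\Gamma'$, and $\tilde g$ is integer valued on it. This is a contradiction.

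By (F3) and Step 2, each $\Gamma$ is joined to a positive and to a negative nodal domain. If $\Gamma$ is unbounded, both can be chosen unbounded, since the bounded nodal domains all lie in one ball. If $N$ components are each joined to two out of $m$ nodal domains, the absence of cycles gives $2N\leq N+m-1$. Hence
\begin{equation}\label{eq:forest}
\#\{\text{components of }Z\cap D\}\leq\#\{\text{nodal domains in }D\}-1\,,
\end{equation}
and the same inequality holds when only unbounded sets are counted on both sides. This proves Theorem \ref{thm:ends}.\qed

\subsection{Counting the ends --- Proof of Theorem \ref{thm:mult} and Corollary \ref{cor:sharp}}
Let $D$ be as above, and let $\Omega_1,\dots,\Omega_m$, $m\geq2$, be distinct unbounded nodal domains in $D$. We will show that
\begin{equation}\label{eq:goal}
m\leq k+1\,.
\end{equation}
Throughout, $R\to\infty$ along a sequence with $V_R\to k|\cC|$, and we pass to subsequences freely. Constants may depend on $u$ and $m$, but not on $R$. Set $A=B_2\setminus\overline{B_{1/2}}$.

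\smallskip
\noindent{\bf Step 1.} A partition of unity.

For large $R$, the annulus $U=B_{4R}\setminus\overline{B_{R/4}}$ lies in $D$ and $u$ is stable in it. Let $\chi_i={\bf 1}_{\Omega_i}$ for $i<m$, and $\chi_m=1-\sum_{i<m}\chi_i$. Let $v_i$ be given by Lemma \ref{lem:exist} in $U$ with $\lambda=1/m$. By uniqueness $\sum v_i=1$, so
$$\theta_i\geq0\,,\qquad\sum_i\theta_i=1\,.$$
For $S\subset\{1,\dots,m\}$, write $\chi_S$ and $v_S$ for the sums over $i\in S$. The pair $(\chi_S,v_S)$ is admissible, with $\theta_S=\sum_{i\in S}\theta_i$. Since $y_S^2\leq p^2\leq4e$, Proposition \ref{prop:defect} and Theorem \ref{thm:energy} give
\begin{equation}\label{eq:Dbound}
\int_{B_r(x)}\cD_S\leq Cr^{n-3}\qquad\text{for }x\in R\overline A\,,\quad L\leq r\leq R/32\,.
\end{equation}
By a covering, $\int\cD_S\leq CR^{n-3}$ over the $R/64$-neighbourhood of $RA$.

\smallskip
\noindent{\bf Step 2.} The varifold of a pair of domains.

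For $i\neq l$, set $\Psi_{il}=\Phi(\theta_i)\Phi(\theta_l)$. At most two of the $\theta_i$ can exceed $\frac25$, so $\sum_{i<l}\Psi_{il}\leq1$. By \eqref{eq:Phi},
\begin{equation}\label{eq:Psi}
e|\nabla\Psi_{il}|\leq C(\cD_i+\cD_l)\,.
\end{equation}
Replace $e$ by $\Psi_{il}e$ in \eqref{eq:VR}, and let $V^{il}$ be the limit varifold in $A$. Then $\sum_{i<l}V^{il}\leq k|\cC|$.

For $X\in C_c^1(A;\R^n)$, the identity $\dv T=0$ together with \eqref{eq:Dbound} and \eqref{eq:Psi} gives
$$
R^{1-n}\Big|\int\Psi_{il}\,T:(DX)(x/R)\,dx\Big|\leq CR^{2-n}\int_{RA}e|\nabla\Psi_{il}|\leq\frac CR\,.
$$
Now $T=e({\rm Id}-\nu\otimes\nu)+(e-|\nabla u|^2)\nu\otimes\nu$. By \eqref{eq:discrepancy}, $V^{il}$ is stationary in $A$. It does not charge $\sing\cC$, and $\reg\cC\cap A$ is connected. The constancy theorem gives constants $\kappa_{il}=\kappa_{li}\geq0$ with
\begin{equation}\label{eq:kappa}
V^{il}=\kappa_{il}|\cC|\quad\text{in }A\,,\qquad\sum_{i<l}\kappa_{il}\leq k\,.
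\end{equation}

\noindent{\bf Claim.} For every nonempty proper subset $S$, there are $i\in S$ and $l\notin S$ with $\kappa_{il}\geq1$.

\smallskip
We prove the claim in the next two steps.

\smallskip
\noindent{\bf Step 3.} Choice of a good point.

For large $R$, the colouring $\chi_S$ takes both values on the connected sphere $\partial B_R$. So it takes both values in $B_1(x)$ for some $x\in\partial B_R$. Proposition \ref{prop:growth} in $B_{R/32}(x)$, with \eqref{eq:Phi} and \eqref{eq:Dbound}, gives
$$\int_{B_{R/32}(x)}\Phi(\theta_S)e\geq cR^{n-1}\,.$$
Thus the rescaled measures $\Phi(\theta_S)e\,dx$ have a nonzero limit in $A$. This limit is bounded by a multiple of $\cH^{n-1}$ restricted to $\cC$, so its support contains a point $z_0\in\reg\cC\cap A$. Fix $\delta>0$ with $\overline{B_{2\delta}(z_0)}\subset A\setminus\sing\cC$, and set
$$
F_R=\big\{x\in B_{2\delta R}(Rz_0):\ t(x)\leq\tfrac34\,,\ \tfrac25<\theta_S(x)<\tfrac35\big\}\,.
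$$
Apply Lemma \ref{lem:hardy} to $f=\eta\,\varphi(\theta_S)$, with $\eta$ a cutoff between $B_{\delta R}(Rz_0)$ and $B_{2\delta R}(Rz_0)$. By \eqref{eq:Dbound} and Theorem \ref{thm:energy}, with constants now depending also on $\delta$ and on the sequence,
$$
cR^{n-1}\leq\int_{B_{\delta R}(Rz_0)}\Phi(\theta_S)e\leq CR^{n-3}+C|F_R|\,.
$$
So $|F_R|\geq cR^{n-1}$ for large $R$. By Fubini's theorem and \eqref{eq:Dbound}, there is $x_R\in F_R$ with
\begin{equation}\label{eq:good}
\sum_i\int_{B_{R^{1/n}}(x_R)}|G_i|^2\leq\frac{CR\cdot R^{n-3}}{|F_R|}\leq\frac CR\,.
\end{equation}

\noindent{\bf Step 4.} Proof of the claim.

The translates $u(x_R+\cdot)$ converge to a stable solution $u_\infty$ with $|u_\infty(0)|\leq\frac34$. It is therefore nonconstant. It inherits the energy bound, so it satisfies \eqref{eq:densone}.

By \eqref{eq:basic} and \eqref{eq:adm}, the functions $\theta_i(x_R+\cdot)$ are uniformly Lipschitz on bounded sets. By \eqref{eq:good} they converge locally uniformly to constants $\alpha_i$, and Lemma \ref{lem:local} gives $\alpha_i\in\{0,\frac12,1\}$. We have $\sum_i\alpha_i=1$ and $\sum_{i\in S}\alpha_i\in[\frac25,\frac35]$. Hence $\alpha_i=\alpha_l=\frac12$ for some $i\in S$ and $l\notin S$. For this pair, $\Psi_{il}(x_R+\cdot)\to1$ locally uniformly.

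Let $z=\lim x_R/R\in A\setminus\sing\cC$. For fixed $r\geq L$ and small $s>0$, integrate \eqref{eq:mono} using \eqref{eq:Dbound} and \eqref{eq:Psi}:
$$
(sR)^{1-n}\int_{B_{sR}(x_R)}\Psi_{il}\,e\geq r^{1-n}\int_{B_r(x_R)}\Psi_{il}\,e-\frac Cr\,.
$$
Let first $R\to\infty$ and then $r\to\infty$. By \eqref{eq:kappa} and \eqref{eq:densone},
$$
\kappa_{il}\,\cH^{n-1}\big(\cC\cap\overline{B_s(z)}\big)\geq\omega_{n-1}s^{n-1}\,.
$$
So $z$ is a regular point of $\cC$, and letting $s\to0$ gives $\kappa_{il}\geq1$. The claim is proved.

\smallskip
\noindent{\bf Step 5.} Conclusion.

By the claim, the graph on $\{1,\dots,m\}$ with edges $\{i,l\}$ such that $\kappa_{il}\geq1$ is connected. It has at least $m-1$ edges, so \eqref{eq:kappa} gives \eqref{eq:goal}.

The version of \eqref{eq:forest} for unbounded sets now gives $N(u)\leq k$. Lemma \ref{lem:unbounded} and Theorem \ref{thm:ends} give $N(u)\geq1$. For $D=\R^n$, Theorem \ref{thm:courant} and \eqref{eq:goal} show that there are at most $nI+k+1$ nodal domains. By \eqref{eq:forest}, $Z$ has at most $nI+k$ components. This proves Theorem \ref{thm:mult}.

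Corollary \ref{cor:sharp} follows from Theorems \ref{thm:mult} and \ref{thm:k}, since $n\geq3+4k(k-1)$ is equivalent to $(2k-1)^2\leq n-2$. The value $N(u)=1$ is attained by $\tanh(x_n/\sqrt2)$, and the larger values by the solutions in Theorem \ref{thm:k}(ii).\qed

\end{document}
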